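# Sharp Sobolev regularity of infinity-harmonic functions in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hessian of an ∞-harmonic function of two or three variables is a function in weak $L^{3/2}$, with a universal interior estimate. In particular, such functions belong to $W^{2,q}_{\rm loc}$ for every $q<3/2$. This is the Sobolev regularity predicted by Aronsson's example $|x_1|^{4/3}-|x_2|^{4/3}$, and it is optimal. We also obtain twice differentiability almost everywhere, $|Du|\in W^{1,2}_{\rm loc}$ in three dimensions, and a weak $L^{3/2}$ Hessian estimate for planar $p$-harmonic functions that is uniform in $p\ge2$.

## 1. Introduction

A continuous function is *∞-harmonic* if it is a viscosity solution of
$$\Delta_\infty u:=D^2u\,Du\cdot Du=0 .$$
Aronsson's solution $u_A=|x_1|^{4/3}-|x_2|^{4/3}$ [1] belongs to $C^{1,1/3}$ and to $W^{2,q}_{\rm loc}$ for $q<3/2$, but not to $W^{2,3/2}_{\rm loc}$. It has long been conjectured that every ∞-harmonic function has this regularity.

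### Previous results

The Hölder half of the conjecture has seen much progress. In the plane, Savin [14] proved $C^1$ regularity, Evans and Savin [6] proved $C^{1,\alpha}$, and Xu [16] recently reached $C^{1,1/3}$. In higher dimensions, Evans and Smart [7] proved everywhere differentiability. A recent preprint of OpenAI [12] proves $C^{1,\alpha}$ regularity with a non-explicit exponent.

Much less is known about the Sobolev half.

* In the plane, Koch, Zhang and Zhou [11] proved that $|Du|^\alpha\in W^{1,2}_{\rm loc}$ for $\alpha>0$, and that the distributional determinant $-\det D^2u$ is a nonnegative measure; see also [4]. These estimates do not control the second derivative tangent to the level sets, which is the most singular one for $u_A$.
* Dong, Peng, Zhang and Zhou [3] extended the algebraic identity behind [11] to an inequality in all dimensions. They deduced $L^2$ Hessian estimates for $p$-harmonic functions when $p<3+\frac2{n-2}$. Even in the plane, their constants blow up as $p\to\infty$. Kim [10], building on work of Jin, gives three-dimensional estimates for each fixed finite $p>2$.
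* Peng, Zhang and Zhou [13] obtained second-order results for the special class of ∞-harmonic potentials of convex rings.

To my knowledge, it was not known whether the second derivatives of a general ∞-harmonic function are locally integrable, or even measures, in any dimension $n\ge2$.

### New results

Throughout, $|M|$ is the operator norm of a matrix $M$, and $C,c$ are positive absolute constants.

**Theorem 1.** *Let $n\in\{2,3\}$, let $u$ be bounded and ∞-harmonic in $B_{2r}\subset\mathbb R^n$, and put $\omega=\operatorname{osc}_{B_{2r}}u$.*

*(a) We have $u\in W^{2,q}(B_r)$ for every $1\le q<3/2$, and*
$$\big|\{x\in B_r:|D^2u(x)|>t\}\big|\le C\,r^n\Big(\frac{\omega}{r^2t}\Big)^{3/2}\qquad\text{for all }t>0 .$$

*(b) We have $|Du|\in W^{1,2}(B_r)$, and $\int_{B_r}\big|D|Du|\big|^2\le C r^{n-4}\omega^2$.*

*(c) At almost every point, $u$ has a second-order Taylor expansion and $\Delta_\infty u=0$ holds pointwise.*

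Part (a) is sharp, since $|\{|D^2u_A|>t\}\cap B_1|\ge c\,t^{-3/2}$ for large $t$. For $n=2$, part (b) is due to [11].

The second theorem is a counterpart of the planar Hessian estimate of [3] that survives the limit $p\to\infty$.

**Theorem 2.** *Let $2\le p<\infty$ and let $u$ be $p$-harmonic in $B_{2r}\subset\mathbb R^2$. Then, with $C$ independent of $p$,*
$$\big|\{x\in B_r:|D^2u(x)|>t\}\big|\le C\,r^2\Big(\frac{\|Du\|_{L^\infty(B_{2r})}}{r\,t}\Big)^{3/2}\qquad\text{for all }t>0 .$$

I do not settle the case $n\ge4$. Section 6 explains where the argument stops.

### Method

The estimates of [3, 11] come from divergence identities that are quadratic in the Hessian. Here we differentiate the regularized equation twice and test it with convex functions of linear growth in the eigenvalues of the Hessian. After an integration by parts along $Du$, each eigenvalue contributes a term of Hardy type whose critical exponent is exactly $3/2$.

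One cubic interaction between the eigenvalues remains. In dimension three its leading part is a positive multiple of $|\det D^2u|$, which is the favourable sign. The proof uses none of the $C^1$ theory of ∞-harmonic functions.

## 2. An integral inequality for the eigenvalues of the Hessian

In this section the dimension $n$ is arbitrary. Let $\varepsilon>0$, and let $v$ be a smooth solution, in an open subset of $\mathbb R^n$, of
$$\Delta_\infty v+\varepsilon\Delta v=0. \tag{1}$$
Write
$$V=Dv,\qquad M=D^2v,\qquad a=V\otimes V+\varepsilon I,\qquad \dot f=V\cdot Df .$$
The linearization of (1) is
$$Lf=a:D^2f+2\,MV\cdot Df .$$

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $M$. They are locally Lipschitz. Put $\sigma_1=\sum_i\lambda_i$ and $\sigma_2=\sum_{i<j}\lambda_i\lambda_j$. Let $\sigma_{1,i}$ and $\sigma_{2,i}$ be the same symmetric functions with $\lambda_i$ omitted.

**Lemma 3.** *With $L$ acting entrywise,*
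$$LM+2(M\dot M+\dot MM)+2M^3=0. \tag{2}$$
*The formal adjoint of $L$ is*
$$L^*\eta=a:D^2\eta+2\sigma_1\dot\eta+2\sigma_2\eta. \tag{3}$$

*Proof.* Differentiating (1) in $x_k$ gives $a_{ij}v_{ijk}+2v_{ij}v_jv_{ik}=0$. Differentiating again in $x_l$ gives
$$a_{ij}v_{ijkl}+2v_{ij}v_jv_{ikl}+2v_{il}v_jv_{ijk}+2v_{ik}v_jv_{ijl}+2v_{ik}v_{ij}v_{jl}=0,$$
which is (2).

Since $\partial_ja_{ij}=(MV+\sigma_1V)_i$, we have
$$L^*\eta=\partial_{ij}(a_{ij}\eta)-2\operatorname{div}(\eta MV)=a:D^2\eta+2\sigma_1\dot\eta+\eta\operatorname{div}(\sigma_1V-MV).$$
Finally, $\operatorname{div}(\sigma_1V-MV)=\sigma_1^2-\operatorname{tr}M^2=2\sigma_2$. ∎

The last identity holds for any smooth function and is the one used in [3, 11]. Two integrations by parts turn it into
$$2\int\sigma_2\,\eta=\int\big(D^2\eta\,V\cdot V-|V|^2\Delta\eta\big),\qquad\eta\in C_c^\infty. \tag{4}$$

**Proposition 4.** *Let $g_1,\dots,g_n\in C^2(\mathbb R)$ be convex, with $g_1'\ge g_2'\ge\dots\ge g_n'$ on $\mathbb R$. Put $Y_i(t)=g_i(t)-tg_i'(t)$. Then, for every $0\le\eta\in C_c^\infty$,*
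$$\int\eta\sum_i\Big[g_i''\dot\lambda_i^2+2Y_i\,(\dot\lambda_i+\lambda_i^2)-2g_i\,\sigma_{2,i}\Big]\le\int\sum_i g_i\,\big[a:D^2\eta+2\sigma_{1,i}\,\dot\eta\big], \tag{5}$$
*where $g_i$, $g_i''$ and $Y_i$ are evaluated at $\lambda_i$.*

*Proof.* We handle multiple eigenvalues through the semiconvexity of partial sums, as in Székelyhidi and Weinkove [15].

*Step 1: partial sums.* The function $S_j=\lambda_1+\dots+\lambda_j$ is the maximum of $\sum_{i\le j}Me_i\cdot e_i$ over orthonormal systems $(e_i)$. These functions are locally bounded in $C^2$, uniformly in the system, so $S_j$ is locally semiconvex.

Hence $D^2S_j$ is a matrix-valued measure with nonnegative singular part. By Alexandrov's theorem, $S_j$ has a second-order expansion almost everywhere, and the Hessian in this expansion is the density of the absolutely continuous part [5, Chapter 6]. In particular $D\lambda_i\in BV_{\rm loc}$, and
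$$\mu_i:=L\lambda_i+4\lambda_i\dot\lambda_i+2\lambda_i^3$$
is a Radon measure. We claim that
$$\mu_1+\dots+\mu_j\ge0\quad(j<n),\qquad\mu_1+\dots+\mu_n=0. \tag{6}$$

Let $x_0$ be a point where every $S_j$ has a second-order expansion. Fix an orthonormal basis with $M(x_0)e_i=\lambda_i(x_0)e_i$, and put $M_{ii}(x)=M(x)e_i\cdot e_i$. For each $j$, the function $S_j-\sum_{i\le j}M_{ii}$ is nonnegative and vanishes at $x_0$. So at $x_0$ we have $D\lambda_i=DM_{ii}$ for all $i$, and by (2),
$$LS_j\ge\sum_{i\le j}LM_{ii}=-\sum_{i\le j}\big(4\lambda_i\dot\lambda_i+2\lambda_i^3\big).$$
The singular part of $LS_j$ is nonnegative because $a\ge0$. For $j=n$, the function $S_n=\operatorname{tr}M$ is smooth and equality holds. This proves (6).

*Step 2: convex functions of the eigenvalues.* The continuous functions $g_i'(\lambda_i)$ are nonincreasing in $i$, because
$$g_i'(\lambda_i)\ge g_i'(\lambda_{i+1})\ge g_{i+1}'(\lambda_{i+1}).$$
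Summation by parts and (6) therefore give $\sum_ig_i'(\lambda_i)\mu_i\ge0$.

By the product rule for a Lipschitz function times a $BV$ function,
$$L\big(g_i(\lambda_i)\big)=g_i'\,L\lambda_i+g_i''\,\big(\dot\lambda_i^2+\varepsilon|D\lambda_i|^2\big).$$
Thus $G=\sum_ig_i(\lambda_i)$ satisfies, in the sense of measures,
$$LG\ge\sum_i\big[g_i''\dot\lambda_i^2-4g_i'\lambda_i\dot\lambda_i-2g_i'\lambda_i^3\big].$$

*Step 3: integration by parts along $V$.* Put $F=2\sum_i\lambda_ig_i(\lambda_i)$. Then
$$\operatorname{div}(FV)=2\sum_i\big[(g_i+\lambda_ig_i')\dot\lambda_i+\sigma_1\lambda_ig_i\big].$$
Using $\sigma_1\lambda_i-\sigma_2=\lambda_i^2-\sigma_{2,i}$, we obtain
$$LG+\operatorname{div}(FV)-2\sigma_2G\ge\sum_i\Big[g_i''\dot\lambda_i^2+2Y_i(\dot\lambda_i+\lambda_i^2)-2g_i\sigma_{2,i}\Big].$$
Test this inequality with $\eta$. By (3), the left side becomes
$$\int\big[G\,a:D^2\eta+(2\sigma_1G-F)\dot\eta\big].$$
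Since $2\sigma_1G-F=2\sum_ig_i\sigma_{1,i}$, this proves (5). ∎

## 3. The a priori estimate in dimension three

### A family of convex functions

Suppose $g''>0$ and $Y=g-tg'$. Completing the square gives
$$g''(t)z^2+2Y(t)(z+t^2)\ \ge\ \Gamma_g(t):=2t^2Y(t)-\frac{Y(t)^2}{g''(t)}\qquad\text{for all }z\in\mathbb R. \tag{7}$$

Because $Y'=-tg''$, the quantity $\Gamma_g$ vanishes when $Y=|t|^{-1/2}$. The minimizing value is then $z=-2t^2$, which is exactly the relation $\dot\lambda=-2\lambda^2$ satisfied by the eigenvalues of $D^2u_A$. We use a function that follows this critical profile up to height $T$ and decays faster afterwards.

**Lemma 5.** *For every $T\ge2$ there are a smooth function $g=g_T$ with $g''>0$ and a number $A\in[0,\pi/2]$ such that, for all $t\in\mathbb R$,*
$$0\le g(t)-A|t|\le1,\qquad0<Y(t)\le1,\qquad\Gamma_g(t)\ge\tfrac14\sqrt T\,|t|\,\mathbf 1_{\{|t|\ge T\}}-2 .$$

*Proof.* Let $Y(t)=(1+t^2)^{-1/4}(1+t^2/T^2)^{-1/4}$. Define the even function $g$ by $g(0)=1$, $g'(0)=0$ and
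$$g''(t)=-\frac{Y'(t)}t=\frac{Y(t)}2\Big(\frac1{1+t^2}+\frac1{T^2+t^2}\Big).$$
Then $g-tg'=Y$ and $0<g''\le(1+t^2)^{-1}$. So $A:=g'(+\infty)\le\pi/2$.

On $[0,\infty)$, the function $g(t)-At$ decreases from the value $1$. Since $Y(t)=\int_t^\infty sg''(s)\,ds$, it also satisfies
$$g(t)-At=Y(t)-t\int_t^\infty g''(s)\,ds=\int_t^\infty(s-t)g''(s)\,ds\ge0 .$$

A direct computation gives
$$\Gamma_g(t)=2Y(t)\Big(t^2-\frac{(1+t^2)(T^2+t^2)}{1+T^2+2t^2}\Big)=2Y(t)\,\frac{t^4-T^2}{1+T^2+2t^2}\ \ge\ -2 .$$
For $|t|\ge T$ we have
$$Y(t)\ge\frac{\sqrt{T/2}}{|t|},\qquad t^4-T^2\ge\tfrac34t^4,\qquad 1+T^2+2t^2\le4t^2 .$$
Hence $\Gamma_g(t)\ge\frac3{8\sqrt2}\sqrt T|t|\ge\frac14\sqrt T|t|$ there. ∎

We will also use the standard iteration lemma [8, Lemma 6.1].

**Lemma 6.** *Let $f\ge0$ be bounded on $[r_0,R_0]$, and let $B\ge0$ and $k>0$. Suppose that*
$$f(r)\le\tfrac12f(R)+B(R-r)^{-k}\qquad\text{whenever }r_0\le r<R\le R_0 .$$
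*Then $f(r_0)\le C(k)B(R_0-r_0)^{-k}$.*

### The estimate

From now on $n=3$, and we put
$$K=|\lambda_1\lambda_2|+|\lambda_1\lambda_3|+|\lambda_2\lambda_3| .$$

**Proposition 7.** *Let $0<\varepsilon\le1$. Let $v$ be a smooth solution of (1) near $\overline{B_1}\subset\mathbb R^3$, with $|Dv|\le1$ in $B_1$. Then*
$$\int_{B_{1/2}}\big(|M|+K+|\det M|\big)\le C, \tag{8}$$
$$\int_{B_{1/2}}(|M|-T)_+\le C\,T^{-1/2}\qquad\text{for all }T>0. \tag{9}$$

*Proof.* The matrix $a$ is positive definite and $a:M=0$. Hence
$$\lambda_1\ge0\ge\lambda_3. \tag{10}$$

Define the bounded nondecreasing functions
$$\mathcal H(r)=1+\int_{B_r}|M|,\qquad\mathcal K(r)=\int_{B_r}K .$$
Given $\frac12\le r<R\le1$, put $d=R-r$. Choose $\eta\in C_c^\infty(B_R)$ with $0\le\eta\le1$, $\eta=1$ on $B_r$, $|D\eta|\le Cd^{-1}$ and $|D^2\eta|\le Cd^{-2}$. Then $|\dot\eta|\le Cd^{-1}$ and $|a:D^2\eta|\le Cd^{-2}$.

*Step 1: $\mathcal K$ is controlled by $\mathcal H$.* Let $\delta\ge1/d$. Apply Proposition 4 with
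$$g_1(t)=t,\qquad g_2(t)=\sqrt{t^2+\delta^2},\qquad g_3(t)=-t ,$$
and write $\gamma=g_2(\lambda_2)$.

On the left of (5), we have $g_i''=Y_i=0$ for $i=1,3$. For $i=2$ we have $Y_2=\delta^2/g_2$ and $g_2''=\delta^2/g_2^3$, so
$$\Gamma_{g_2}(t)=\frac{\delta^2(t^2-\delta^2)}{g_2(t)}\ge-\delta^3 .$$
By (10), the interaction term is
$$-2\sum_ig_i\sigma_{2,i}=-2\big(\lambda_1\lambda_2\lambda_3+\gamma\lambda_1\lambda_3-\lambda_1\lambda_2\lambda_3\big)=2\gamma|\lambda_1\lambda_3| .$$

On the right of (5), we have $0\le\sum_ig_i\le3|M|+\delta$ and
$$\Big|\sum_ig_i\sigma_{1,i}\Big|=\big|\lambda_2(\lambda_1-\lambda_3)+\gamma(\lambda_1+\lambda_3)\big|\le2K+\delta|M| .$$
Since $1\le d^{-1}\le\delta$ and $\mathcal H\ge1$, it follows that
$$\int\eta\,\gamma\,|\lambda_1\lambda_3|\le C\delta^3\,\mathcal H(R)+Cd^{-1}\mathcal K(R). \tag{11}$$

Next we claim that
$$K\le\sigma_2+4|\lambda_1\lambda_3| .$$
Indeed, if $\lambda_2\ge0$, then $K-\sigma_2=2|\lambda_3|(\lambda_1+\lambda_2)\le4|\lambda_1\lambda_3|$. The case $\lambda_2\le0$ is symmetric.

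By (4), $\int\sigma_2\eta\le Cd^{-2}$. Since $\gamma\ge\delta$, inequality (11) now gives
$$\mathcal K(r)\le C\delta^2\,\mathcal H(R)+\frac C{\delta d}\,\mathcal K(R).$$
Take $\delta=N/d$, with $N$ a large absolute constant. Then
$$\mathcal K(r)\le\tfrac12\mathcal K(R)+Cd^{-2}\mathcal H(R).$$
Lemma 6 and the monotonicity of $\mathcal H$ yield
$$\mathcal K(r)\le C(R-r)^{-2}\,\mathcal H(R)\qquad\text{for all }\tfrac12\le r<R\le1. \tag{12}$$

*Step 2: a tail estimate.* Let $T\ge2$. Apply Proposition 4 with $g_1=g_2=g_3=g_T$ from Lemma 5. By (10),
$$-\sum_i|\lambda_i|\,\sigma_{2,i}=-|\lambda_2|\lambda_1\lambda_3=|\det M|\ge0. \tag{13}$$
Since $0\le g_T(t)-A|t|\le1$, we obtain
$$-2\sum_ig_i\sigma_{2,i}\ge-2K,\qquad0\le\sum_ig_i\le C(1+|M|),\qquad\Big|\sum_ig_i\sigma_{1,i}\Big|\le C(K+|M|).$$
So (5), (7) and Lemma 5 give
$$\sqrt T\int_{B_r\cap\{|M|\ge T\}}|M|\le Cd^{-2}\mathcal H(R)+Cd^{-1}\mathcal K(R).$$
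Use this with $R$ replaced by $(r+R)/2$, and then apply (12). The result is
$$\int_{B_r\cap\{|M|\ge T\}}|M|\le C\,T^{-1/2}(R-r)^{-3}\,\mathcal H(R)\qquad(T\ge2). \tag{14}$$

*Step 3: absorption.* By (14),
$$\mathcal H(r)\le CT+CT^{-1/2}d^{-3}\mathcal H(R).$$
Take $T=N'd^{-6}$, with $N'$ a large absolute constant. Then $\mathcal H(r)\le\frac12\mathcal H(R)+Cd^{-6}$, and Lemma 6 gives $\mathcal H(7/8)\le C$.

Now (12) gives $\mathcal K(3/4)\le C$. Since $\gamma\ge|\lambda_2|$, inequality (11) with $r=\frac12$, $R=\frac34$ and $\delta=4$ bounds $\int_{B_{1/2}}|\det M|$. This proves (8).

Estimate (9) follows from (14) when $T\ge2$, and from (8) when $T<2$. ∎

## 4. Proof of Theorem 1

We use the following result of Evans and Smart [7, Theorem 2.1], which holds in every dimension; see also [11, Theorem 3.1]. The identification of the limit rests on Jensen's uniqueness theorem [9].

> Let $u$ be ∞-harmonic near the closure of a ball $U\subset\mathbb R^n$. For $0<\varepsilon\le1$, equation (1) has a solution $u^\varepsilon\in C^\infty(U)\cap C(\overline U)$ with $u^\varepsilon=u$ on $\partial U$. On each $U'\Subset U$, the gradient $Du^\varepsilon$ is bounded in terms of $n$, $\max_{\partial U}|u|$ and $\operatorname{dist}(U',\partial U)$ only. Moreover, $u^\varepsilon\to u$ uniformly as $\varepsilon\to0$.

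A planar ∞-harmonic function remains ∞-harmonic when a dummy variable is added, so it suffices to treat $n=3$. By scaling and covering, we may assume that $u$ is ∞-harmonic near $\overline{B_2}$ with $|u|\le1$, and prove the assertions on $B_{1/2}$.

Take $U=B_2$. Then $|Du^\varepsilon|\le\Lambda$ in $B_1$ for an absolute constant $\Lambda\ge1$. The function $v=u^\varepsilon/\Lambda$ solves (1) with parameter $\varepsilon/\Lambda^2$, so Proposition 7 applies to it.

**Proof of (a).** By (9),
$$\int_{B_{1/2}}(|D^2u^\varepsilon|-T)_+\le CT^{-1/2}\qquad(T>0). \tag{15}$$
Chebyshev's inequality gives $|\{|D^2u^\varepsilon|>2T\}\cap B_{1/2}|\le CT^{-3/2}$. Hence $u^\varepsilon$ is bounded in $W^{2,q}(B_{1/2})$ for each $1<q<3/2$, and it converges weakly to $u$ in that space.

The integrand in (15) is a convex function of the Hessian, so (15) also holds for $u$. Chebyshev's inequality then gives (a).

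**Proof of (b).** Equation (1) gives $\Delta v\,\Delta_\infty v\le0$. In an orthonormal eigenbasis of $M$, we therefore have
$$|MV|^2\le|MV|^2-\Delta v\,\Delta_\infty v=-\sum_iV_i^2\lambda_i\sigma_{1,i}\le K|V|^2 .$$
Thus $\big|D|V|\big|^2\le K$ almost everywhere. By (8), $|Du^\varepsilon|$ is bounded in $W^{1,2}(B_{1/2})$ by an absolute constant. The $W^{2,q}$ bound and Rellich's theorem give $Du^\varepsilon\to Du$ in $L^1(B_{1/2})$. Part (b) follows by lower semicontinuity.

**Proof of (c).** Let $\ell$ be an affine function. Then $u^\varepsilon-\ell$ solves a linear elliptic equation with no lower-order terms. Letting $\varepsilon\to0$, we see that $u-\ell$ satisfies the maximum and minimum principles on every ball in $B_2$.

Fix $q\in(1,3/2)$. For a point $x_0$, put
$$u_h(y)=\frac{u(x_0+hy)-u(x_0)-h\,Du(x_0)\cdot y}{h^2},\qquad Q(y)=\tfrac12D^2u(x_0)y\cdot y .$$
For almost every $x_0$, we have $u_h\to Q$ in $W^{2,q}(B_3)$ as $h\to0$. This follows from Lebesgue's theorem and the $L^q$-differentiability of Sobolev functions [17, §3.4]. We show that the convergence is uniform on $B_1$.

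Let $z\in B_1$ and $0<\rho<1$, and let $\ell$ be the affine function tangent to $Q$ at $z$. For every $s\in(\rho,2\rho)$, the maximum and minimum principles give
$$|u_h(z)-Q(z)|\le\max_{\partial B_s(z)}|u_h-\ell|\le\max_{\partial B_s(z)}|u_h-Q|+2|D^2u(x_0)|\rho^2 .$$
Since $q>1$, the space $W^{2,q}$ on a two-dimensional sphere embeds in $C^0$. By Fubini's theorem, we can therefore choose $s$ so that
$$\max_{\partial B_s(z)}|u_h-Q|\le C(q,\rho)\|u_h-Q\|_{W^{2,q}(B_3)} .$$
Letting $h\to0$ and then $\rho\to0$ proves uniform convergence.

So $u$ has a second-order Taylor expansion at $x_0$. At such a point, the definition of viscosity solution gives $\Delta_\infty u(x_0)=0$. ∎

## 5. Proof of Theorem 2

We use some classical facts about a planar $p$-harmonic function $u$; see [2], and [3, Corollary 1.2 and Remark 3.5]. It belongs to $C^1\cap W^{2,2}_{\rm loc}$ and is smooth where $Du\ne0$. Its complex gradient is quasiregular, so $Du$ is either constant or an open map.

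Put $\theta=1/(p-1)\in(0,1]$ and $w=|Du|$. Where $w>0$, write locally
$$\nu=Du/w=(\cos\varphi,\sin\varphi),\qquad\tau=(-\sin\varphi,\cos\varphi).$$
Subscripts $\nu$ and $\tau$ denote directional derivatives. Put $\kappa=\varphi_\tau$ and $b=\varphi_\nu$, so that $\operatorname{div}\nu=\kappa$ and $\operatorname{div}\tau=-b$.

The symmetry of $D^2u$ gives $w_\tau=bw$, and the equation gives $w_\nu=-\theta\kappa w$. In the frame $(\nu,\tau)$, it follows that
$$D^2u=w\begin{pmatrix}-\theta\kappa&b\\ b&\kappa\end{pmatrix},\qquad-\det D^2u=w^2(b^2+\theta\kappa^2)\ge|Dw|^2 .$$
Also, $D^2u=0$ almost everywhere on $\{w=0\}$. Identity (4) extends to $W^{2,2}$ functions by density. Hence, for $0\le\eta\in C_c^\infty$,
$$\int\eta|Dw|^2\le\int\eta\,|\det D^2u|\le C\int w^2|D^2\eta|. \tag{16}$$

**Step 1: an identity.** Let $g=g_T$ and $Y$ be as in Lemma 5, evaluated at $\kappa$. We claim that on $\{w>0\}$,
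$$w\,\partial_{ij}\Big[\frac gw(\nu_i\nu_j+\theta\tau_i\tau_j)\Big]=g''(\kappa_\nu^2+\theta\kappa_\tau^2)+Y\big[2(1-\theta)\kappa_\nu+(2-\theta)\kappa^2-(1-2\theta)b^2\big]. \tag{17}$$

For any smooth $f$, the field $f_\tau\nu-f_\nu\tau$ is divergence free. Taking $f=\varphi$ and $f=\log w$ gives
$$b_\tau=\kappa_\nu+\kappa^2+b^2,\qquad b_\nu=-\theta\kappa_\tau-(1-\theta)\kappa b .$$
Taking $f=b/w$ then shows that
$$Z=w^{-1}\big[(\kappa_\nu+\kappa^2)\nu+(\theta\kappa_\tau+(1-2\theta)\kappa b)\tau\big]$$
is divergence free. Put also
$$W=w^{-1}\big[\kappa\nu+(1-2\theta)b\tau\big].$$

The first divergence of the matrix field on the left of (17) is
$$X=w^{-1}\big[(g'\kappa_\nu+\kappa g)\nu+(\theta g'\kappa_\tau+(1-2\theta)bg)\tau\big]=g'Z+YW .$$
Since $Y'=-\kappa g''$,
$$\operatorname{div}X=g''\,D\kappa\cdot(Z-\kappa W)+Y\operatorname{div}W .$$
Here $w(Z-\kappa W)=\kappa_\nu\nu+\theta\kappa_\tau\tau$, and
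$$w\operatorname{div}W=\kappa_\nu+(1+\theta)\kappa^2+(1-2\theta)(b_\tau-2b^2).$$
Substituting the formula for $b_\tau$ proves (17).

Now complete the square in $\kappa_\nu$, and use $(1-\theta)^2\le1-\theta/2$. This shows that the right side of (17) is at least
$$(1-\tfrac\theta2)\,\Gamma_g(\kappa)-b^2\ \ge\ \tfrac18\sqrt T\,|\kappa|\,\mathbf 1_{\{|\kappa|\ge T\}}-2-b^2. \tag{18}$$

**Step 2: discs on which $w$ is comparable to a constant.** Suppose that $1\le w\le2$ in $B_2$. By (16), $\int_{B_1}b^2\le C$.

Divide (17) by $w$ and integrate against a cutoff as in Section 3. By (18), for $T\ge2$ and $\frac12\le r<R\le1$,
$$\int_{B_r\cap\{|\kappa|\ge T\}}|\kappa|\le CT^{-1/2}(R-r)^{-2}\Big(1+\int_{B_R}|\kappa|\Big).$$
The absorption argument in Step 3 of Proposition 7 gives $\int_{B_{3/4}}|\kappa|\le C$. Hence $|\{|\kappa|>t\}\cap B_{1/2}|\le Ct^{-3/2}$ for all $t>0$. Since $|D^2u|\le2(|\kappa|+|b|)$, the same bound holds for $D^2u$.

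Rescaling gives the following statement. If $0<\max w\le2\min w$ on $\overline{B_\rho(x)}$, then
$$\big|\{|D^2u|>t\}\cap B_{\rho/4}(x)\big|\le C\rho^{1/2}w(x)^{3/2}\,t^{-3/2}. \tag{19}$$

**Step 3: summation near the critical set.** By scaling and covering, we may assume that $w\le1$ in $B_4$ and prove the estimate on $B_1$.

For $x\in B_1$ with $w(x)>0$, let $\rho(x)$ be the largest $\rho\le1$ such that $\max w\le2\min w$ on $\overline{B_\rho(x)}$. Vitali's lemma provides points $x_i$, with $\rho_i=\rho(x_i)$ and $w_i=w(x_i)$, such that the discs $B_{\rho_i/20}(x_i)$ are disjoint and the discs $B_{\rho_i/4}(x_i)$ cover $B_1\cap\{w>0\}$. By (19), it suffices to prove
$$\sum_i\rho_i^{1/2}w_i^{3/2}\le C. \tag{20}$$

The indices with $w_i\le\rho_i$ contribute at most $\sum_i\rho_i^2\le C$.

For any other index, $\rho_i<w_i\le1$. By the maximality of $\rho_i$, the range of $w$ on $\overline{B_{\rho_i}(x_i)}$ is then an interval $[h,2h]$ containing $w_i$. We claim that
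$$\int_{E_i}|\det D^2u|\ge c\,w_i^2,\qquad\text{where }E_i=B_{2\rho_i}(x_i)\cap\{w_i/4<w<2w_i\}. \tag{21}$$
There are two cases.

* Suppose that $w>h$ on some circle $\partial B_s(x_i)$ with $\rho_i<s<2\rho_i$. Then $Du(B_s(x_i))\cap\overline{B_h(0)}$ is nonempty, closed, and relatively open in $\overline{B_h(0)}$, so it is the whole disc. Hence $Du(E_i)$ contains the annulus $\{h/2<|z|<h\}$, and the area formula gives (21).
* Otherwise $\min w\le h$ on every such circle. Also $\max w\ge2h$ on every such circle, because $Du$ is open. Therefore $\int_{\partial B_s(x_i)\cap E_i}|Dw|\ge h$. The Cauchy–Schwarz inequality and integration in $s$ give $\int_{E_i}|Dw|^2\ge ch^2$, which implies (21).

Group these indices into the classes
$$I_k=\{i:2^{-k-1}\le\rho_i/w_i<2^{-k}\},\qquad k\ge0 .$$
If $y\in E_i$ and $i\in I_k$, then $|x_i-y|<2\rho_i$, and $\rho_i$ is comparable to $2^{-k}w(y)$. The discs $B_{\rho_i/20}(x_i)$ are disjoint, so each $y$ lies in at most $C$ of the sets $E_i$ with $i\in I_k$. By (21) and (16),
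$$\sum_{i\in I_k}\rho_i^{1/2}w_i^{3/2}\le2^{-k/2}\sum_{i\in I_k}w_i^2\le C2^{-k/2}\int_{B_3}|\det D^2u|\le C2^{-k/2}.$$
Summing over $k$ proves (20), and hence Theorem 2. ∎

## 6. Higher dimensions

Proposition 4 holds in every dimension. The restriction $n\le3$ enters through the sign of the interaction term $-\sum_ig_i\sigma_{2,i}$, in (11) and (13).

This sign fails for $n\ge4$. The cone $|x|$ is ∞-harmonic in $\mathbb R^4\setminus\{0\}$, and on the unit sphere its Hessian has eigenvalues $(1,1,1,0)$. There $-\sum_i|\lambda_i|\sigma_{2,i}=-3$. This is a limitation of the method and not a counterexample. Whether Theorem 1(a) holds for $n\ge4$ remains open.

## References

1. G. Aronsson, *On certain singular solutions of the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$*, Manuscripta Math. 47 (1984).
2. B. Bojarski, T. Iwaniec, *$p$-harmonic equation and quasiregular mappings*, Banach Center Publ. 19 (1987).
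3. H. Dong, F. Peng, Y. R.-Y. Zhang, Y. Zhou, *Second order regularity for elliptic and parabolic equations involving $p$-Laplacian via a fundamental inequality*, arXiv:1908.01547.
4. H. Dong, F. Peng, Y. R.-Y. Zhang, Y. Zhou, *Jacobian determinants for (nonlinear) gradient of planar ∞-harmonic functions and applications*, arXiv:2209.02659.
5. L. C. Evans, R. F. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992.
6. L. C. Evans, O. Savin, *$C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions*, Calc. Var. PDE 32 (2008).
7. L. C. Evans, C. K. Smart, *Everywhere differentiability of infinity harmonic functions*, Calc. Var. PDE 42 (2011).
8. E. Giusti, *Direct Methods in the Calculus of Variations*, World Scientific, 2003.
9. R. Jensen, *Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient*, Arch. Ration. Mech. Anal. 123 (1993).
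10. S. Kim, *Sharp source thresholds and higher-order Sobolev regularity for degenerate elliptic equations*, arXiv:2612.09698.
11. H. Koch, Y. R.-Y. Zhang, Y. Zhou, *An asymptotic sharp Sobolev regularity for planar infinity harmonic functions*, J. Math. Pures Appl. 132 (2019); arXiv:1806.01982.
12. OpenAI, *Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions*, preprint (2026), github.com/openai/math.
13. F. Peng, Y. R.-Y. Zhang, Y. Zhou, *Regularity from $p$-harmonic potentials to ∞-harmonic potentials in convex rings*, arXiv:2310.08093.
14. O. Savin, *$C^1$ regularity for infinity harmonic functions in two dimensions*, Arch. Ration. Mech. Anal. 176 (2005).
15. G. Székelyhidi, B. Weinkove, *On a constant rank theorem for nonlinear elliptic PDEs*, Discrete Contin. Dyn. Syst. 36 (2016).
16. K. Xu, *Infinity-harmonic functions and inverse mean curvature flow clusters*, arXiv:2607.06698.
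17. W. P. Ziemer, *Weakly Differentiable Functions*, Springer, 1989.
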